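\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Hn}{\mathcal{H}_n}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\title[Uniform concentration of eigenvalues]{Uniform concentration of the
eigenvalues of random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We show that each eigenvalue of a self-adjoint random matrix with
independent bounded entries has normal concentration, with constants
depending neither on the size of the matrix nor on the position of the
eigenvalue in the spectrum. This confirms a conjecture of Alon,
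Krivelevich, and Vu. We also obtain a bound of optimal order for the
simultaneous deviation of several consecutive eigenvalues, and the same
results for singular values. The proofs combine the entropy method with a
trace estimate for the change of a single entry.
\end{abstract}

\maketitle


\section{Introduction} \label{intro}

This paper concerns the fluctuations of the eigenvalues of a self-adjoint
random matrix whose entries are assumed only to be independent and bounded.
The two extreme eigenvalues are convex or concave functions of the matrix,
and Talagrand's inequality \cite{Tal1} shows that their fluctuations are at
most of constant order. We prove the same for all the other eigenvalues.

From now on $X$ is an $n \times n$ self-adjoint random matrix whose entries
$x_{pq}$, $1 \le p \le q \le n$, are independent real or complex random
variables, each supported in a set of diameter at most $D$. These sets may
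vary from entry to entry and may lie anywhere, so $\E X$ is an arbitrary
self-adjoint matrix. We write $\lambda_1(A) \ge \cdots \ge \lambda_n(A)$ for
the eigenvalues of a self-adjoint matrix $A$, and $\M$ for a median. The
letters $C$ and $c$ stand for positive universal constants, which may change
from line to line. Our first result is as follows.

\begin{thm} \label{single}
For all $1 \le k \le n$ and $t > 0$,
\begin{equation} \label{single-ineq}
\P \bigl[ |\lambda_k(X) - \M \lambda_k(X)| \ge t \bigr]
    \le 4 e^{-c t^2 / D^2}.
\end{equation}
\end{thm}

In particular $\Var \lambda_k(X) \le C D^2$ for every $k$. This applies, for
example, to the adjacency matrix of any random graph with independent edges,
whatever the edge probabilities.

For $k = 1$ and $k = n$, the estimate \eqref{single-ineq} goes back to
Krivelevich and Vu \cite{KV}. For general $k$, Alon, Krivelevich, and Vu
\cite{AKV} proved it with $t^2/k^2$ in place of $t^2$, and Meckes
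\cite[Theorem 2]{Meckes} improved this to $t^2/k$. In both results $k$ may
be replaced by $n - k + 1$. It was conjectured in \cite{AKV} that the
concentration which holds for $\lambda_1$ holds for every $\lambda_k$; see
also the discussion in \cite[Section 3]{Meckes}. Theorem \ref{single} proves
this, up to the numerical value of $c$, which we have not tried to optimize.
The matrices in \cite[Theorem 2]{Meckes} satisfy our hypotheses with
$\sqrt{2} D$ in place of $D$.

To our knowledge, the bound of \cite{Meckes} was the best previously
available in this generality. Much finer results are known under additional
hypotheses. For Wigner matrices, and for other models whose variances are
suitably spread out, there are rigidity estimates on nearly the scale of the
eigenvalue spacing \cite{EYY, Dallaporta, AEK}. For very general models,
Brailovskaya and van Handel \cite{BvH} compare the spectrum, as a set, with
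that of a Gaussian matrix, with errors which depend on the dimension.

\medskip

Theorem \ref{single} is essentially the case $m = 1$ of our second result,
which says that the cost of moving $m$ eigenvalues across an interval is
proportional to $m$.

\begin{thm} \label{block}
Let $k, m \ge 1$ with $k + m - 1 \le n$. For all $a \in \R$ and
$t \ge 24 D$,
\begin{equation} \label{block-ineq}
\P \bigl[ \lambda_k(X) \le a \bigr] \,
\P \bigl[ \lambda_{k+m-1}(X) \ge a + t \bigr] \le e^{-c m t^2 / D^2}.
\end{equation}
\end{thm}

Thus the tail bound improves where the spectrum is dense. For instance, if
$m \le k$, $t \ge 24 D$, and
$\M \lambda_{k-m+1}(X) \le \M \lambda_k(X) + t$, then
$$\P \bigl[ \lambda_k(X) \ge \M \lambda_k(X) + 2t \bigr]
    \le 2 e^{-c m t^2 / D^2}.$$
The exponents in both theorems are of optimal order for every $k$ and $m$,
and \eqref{block-ineq} is false for $t = D$. Examples are given in Section
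\ref{rm}.

We do not work with $\lambda_k$ directly, but with a smoothed count of the
eigenvalues above a given level. Concentration for linear statistics of this
kind was first studied through Talagrand's inequality by Guionnet and
Zeitouni \cite{GZ}. What we need is a bound involving only the eigenvalues
close to the given level. To get it, we show that a change of one entry
alters the count by a linear term and a remainder, both of which carry a
weight supported on those eigenvalues. The remainders cannot be summed
pointwise. Instead we reveal the entries one at a time, and normalize each
remainder by those still to come in the same row. Talagrand's inequality is
applied only to two auxiliary convex functions of a single row.

Section \ref{gen-con} contains the probabilistic part of this argument, in
the form of a concentration inequality for a class of nonconvex functions of
$X$. Section \ref{rm} contains the estimate for the smoothed count, the
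proofs of Theorems \ref{single} and \ref{block}, a discussion of their
sharpness, and the version for singular values.


\section{General concentration results} \label{gen-con}

Let $\Hn$ be the space of $n \times n$ self-adjoint matrices. We write
$| \cdot |$ for the Euclidean norm, $\| \cdot \|$ for the operator norm, and
$e_1, \ldots, e_n$ for the standard basis, and we abbreviate $A - zI$ to
$A - z$. For $A \in \Hn$, let
$$r_p(A) = \bigl| (A - i)^{-1} e_p \bigr|,$$
so that $0 < r_p(A) \le 1$. For $1 \le p, q \le n$ we define
$$\sigma_{pq}^2 = \E |x_{pq} - \E x_{pq}|^2, \qquad
  v_{pq} = |x_{pq} - \E x_{pq}|^2 + \sigma_{pq}^2,$$
$$w_{pq} = v_{pq} \, r_p(X)^2 \, r_q(X)^2.$$
If $x_{pq}'$ is an independent copy of $x_{pq}$, then $v_{pq}$ is the
conditional expectation of $|x_{pq} - x_{pq}'|^2$ given $x_{pq}$. Hence
$w_{pq} \le v_{pq} \le D^2$.

We use Talagrand's inequality in the following form, which is the Euclidean
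case of \cite[Corollary 4]{Meckes}.

\begin{thm}[Talagrand \cite{Tal1}] \label{Talagrand}
Let $\xi$ be a random vector in $\C^N$ with independent coordinates, each
supported in a set of diameter at most $D$. If $f : \C^N \to \R$ is convex
and 1-Lipschitz, then for all $t > 0$,
$$\P \bigl[ |f(\xi) - \M f(\xi)| \ge t \bigr] \le 4 e^{-t^2 / 4 D^2}.$$
\end{thm}

Integrating gives $\E (f - \M f)^2 \le 16 D^2$, so that if $f \ge 0$,
\begin{equation} \label{med-rms}
\bigl| (\E f^2)^{1/2} - \M f \bigr| \le 4 D.
\end{equation}

In the main result of this section, convexity is replaced by a second order
condition expressed in terms of the functions $r_p$.

\begin{prop} \label{laplace}
Suppose $D \le 1/8$, and let $K, m \ge 1$. Let $F : \Hn \to \R$,
$\gamma_{pq} : \Hn \to [0, \infty)$ for $p \le q$, and
$\beta_p : \Hn \to [0,1]$ be Borel functions, and set
$Q_{pq} = r_p r_q (\beta_p + \beta_q)$. Assume the following.
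\begin{enumerate}
\item[(a)] $\sum_{p \le q} \gamma_{pq}^2 \le K m$ and
$\sum_p \beta_p^2 \le K m$ everywhere on $\Hn$.
\item[(b)] If $A, B \in \Hn$ agree outside one row and the corresponding
column, then $|F(A) - F(B)| \le 1$.
\item[(c)] If $A, B \in \Hn$ agree outside the positions $(p,q)$ and
$(q,p)$, where $p \le q$, and $\delta = |A_{pq} - B_{pq}| \le 1/8$, then
$$|F(A) - F(B)| \le \delta \gamma_{pq}(A)
    + K \delta^2 \bigl( Q_{pq}(A) + Q_{pq}(B) \bigr).$$
\end{enumerate}
Then for all $|\theta| \le D^{-2}$,
$$\E e^{\theta (F(X) - \E F(X))} \le \exp \bigl[ C_K m D^2 \theta^2 \bigr],$$
where $C_K$ depends only on $K$.
\end{prop}

The proof is a variant of the entropy method (see \cite{Ledoux, BLM}). The
usual tensorization of entropy would lead to the quantity
$\sum_p \beta_p^2 \sum_q w_{pq}$. For each fixed $p$ the inner sum is
bounded with high probability, but the weights $\beta_p$ are random and may
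select precisely the exceptional rows. We therefore use the chain rule for
entropy, which retains an average over the entries not yet revealed. The
next lemma controls that average. The resolvent identities in its proof are
standard in the study of local laws (see, e.g., \cite{EYY}), and Theorem
\ref{Talagrand} is used much as in the distance lemma of Tao and Vu
\cite{TV}.

\begin{lemma} \label{row}
Suppose $D \le 1/8$. Fix $p$ and $T \subseteq \{1, \ldots, n\}$, and let
$W = \sum_{q \in T} w_{pq}$. Let $\E_T$ denote integration over the entries
$x_{pq} = \overline{x_{qp}}$, $q \in T$, with all other entries fixed. If
$h$ is a positive Borel function of these entries such that
$\sup h \le e^{1/D^2} \inf h$, then
$$\E_T \bigl[ h (1 + W)^2 \bigr] \le C \, \E_T h.$$
\end{lemma}

\begin{proof}
We may assume $p = 1$. Write
$$X = \begin{pmatrix} x_{11} & y^* \\ y & Y \end{pmatrix}, \qquad
  G = (X - i)^{-1}, \qquad H = (Y - i)^{-1},$$
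where $y$, $Y$, and $H$ are indexed by $2, \ldots, n$. The matrix $H$ is
fixed under $\E_T$, and $\|G\|, \|H\| \le 1$.

Since $G - G^* = 2i G^* G$, we have
$0 < r_1^2 = \operatorname{Im} G_{11} \le |G_{11}|$, where $r_q = r_q(X)$.
The last $n-1$ rows of the equation $(X - i) G e_1 = e_1$ give
$G e_1 = G_{11} (1, -Hy)$. Thus
$r_1^2 = |G_{11}|^2 (1 + |Hy|^2) \ge r_1^4 (1 + |Hy|^2)$, that is,
\begin{equation} \label{r1}
r_1^2 \le \frac{1}{1 + |Hy|^2}.
\end{equation}
For $q \ne 1$, the vector $G e_q - (G_{1q} / G_{11}) G e_1$ has first
coordinate $0$, and $X - i$ maps it to $e_q$ plus a multiple of $e_1$. It is
therefore equal to $(0, H e_q)$, and so
\begin{equation} \label{rq}
r_1 r_q \le r_1 |H e_q| + \frac{|G_{1q}|}{|G_{11}|} r_1^2
    \le r_1 |H e_q| + |G_{1q}|.
\end{equation}

Let $T' = T \setminus \{1\}$, and define $f_1, f_2, S \ge 0$ by
$$f_1 = |Hy|, \quad
  f_2^2 = \sum_{q \in T'} |y_q - \E y_q|^2 |H e_q|^2, \quad
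  S^2 = \sum_{q \in T'} \sigma_{1q}^2 |H e_q|^2.$$
Using \eqref{r1}, \eqref{rq}, $v_{1q} \le D^2$, and
$\sum_q |G_{1q}|^2 \le 1$, we obtain
\begin{equation} \label{W-bound}
W \le 3 D^2 + 2 \, \frac{S^2 + f_2^2}{1 + f_1^2}.
\end{equation}
Both $f_1$ and $f_2$ are convex 1-Lipschitz functions of
$(y_q)_{q \in T'}$, and by independence
$$\E_T f_1^2 = |H \, \E_T y|^2 + S^2 \ge S^2, \qquad \E_T f_2^2 = S^2.$$
Let $Z = \max_{j = 1, 2} |f_j - \M f_j|$, with medians taken under $\E_T$.
By \eqref{med-rms} and $4D \le 1/2$,
$$S \le f_1 + Z + \tfrac{1}{2}, \qquad
  f_2 \le S + Z + \tfrac{1}{2} \le f_1 + 2Z + 1.$$
Substituting in \eqref{W-bound} gives $1 + W \le C (1 + Z^2)$.

Finally, $h / \E_T h \le e^{1/D^2}$, so Theorem \ref{Talagrand} implies that
for $u \ge 2$,
$$\frac{\E_T [ h \ind_{Z \ge u} ]}{\E_T h}
    \le 8 e^{-(u^2 - 4) / 4 D^2} \le 8 e^{-(u^2 - 4)/4}.$$
Hence $\E_T [h Z^4] \le C \, \E_T h$, and the lemma follows.
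\end{proof}

\begin{proof}[Proof of Proposition \ref{laplace}]
Number the pairs $(p,q)$, $p \le q$, from $1$ to $N = n(n+1)/2$ in any
order. Let $j(p,q) = j(q,p)$ be the number given to $(p,q)$, and write
$x_j, v_j, \gamma_j, Q_j$ accordingly. Let $X^j$ be obtained from $X$ by
replacing $x_j$ with an independent copy $x_j'$, preserving
self-adjointness, and let $\delta_j = |x_j - x_j'| \le D$. Let $\E_{>j}$
denote integration over $x_{j+1}, \ldots, x_N$. Fix $|\theta| \le D^{-2}$
and put
$$h = e^{\theta F(X)}, \quad h^j = e^{\theta F(X^j)}, \quad
  a_j = \E_{>j} h, \quad a_j' = \E_{>j} h^j.$$
By (b), $F$ is bounded, so all the expectations below are finite. We will
show that
\begin{equation} \label{ent-goal}
\Ent h := \E [h \log h] - \E h \log \E h \le C_K m D^2 \theta^2 \, \E h.
\end{equation}

Since $a_0 = \E h$ and $a_N = h$, we have
$\Ent h = \sum_j \E [a_j \log (a_j / a_{j-1})]$. Given
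$x_1, \ldots, x_{j-1}$, the variables $a_j$ and $a_j'$ are independent and
identically distributed with mean $a_{j-1}$. By Jensen's inequality,
symmetry, and the inequality $a - a' \le a \log (a/a')$,
\begin{equation*} \begin{split}
\E \left[ a_j \log \frac{a_j}{a_{j-1}} \right]
& \le \E \left[ a_j \log \frac{a_j}{a_j'} \right]
  = \E \left[ \ind_{a_j \ge a_j'} (a_j - a_j') \log \frac{a_j}{a_j'}
    \right] \\
& \le \E \left[ \ind_{a_j \ge a_j'} \, a_j \log^2 \frac{a_j}{a_j'} \right].
\end{split} \end{equation*}
Jensen's inequality for the density $h / a_j$ gives
$a_j \log (a_j / a_j') \le \E_{>j} [h \log (h / h^j)]$. Therefore
\begin{equation} \label{chain}
\Ent h \le \theta^2 \sum_{j=1}^N \E \left[ \ind_{a_j \ge a_j'}
  \frac{\bigl( \E_{>j} [ h \, |F(X) - F(X^j)| ] \bigr)^2}{a_j} \right].
\end{equation}

Next we claim that
\begin{equation} \label{pointwise}
h \, |F(X) - F(X^j)| \le 2 D h \gamma_j(X)
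    + C_K \delta_j^2 \bigl( h Q_j(X) + h^j Q_j(X^j) \bigr).
\end{equation}
Apply (c) with $A = X$ and $B = X^j$. If the first of the two terms in (c)
is the larger, \eqref{pointwise} is immediate. Otherwise, since
$Q_j \le 2$,
$$|F(X) - F(X^j)| \le 2 K \delta_j^2 \bigl( Q_j(X) + Q_j(X^j) \bigr)
    \le 8 K D^2.$$
In this case $h \le e^{8K} h^j$, and \eqref{pointwise} again follows.

We insert \eqref{pointwise} in \eqref{chain} and estimate the three
resulting squares separately. For the first, we use
$(\E_{>j} [h \gamma_j])^2 / a_j \le \E_{>j} [h \gamma_j^2]$ and then (a). In
the third, the indicator allows us to replace the denominator $a_j$ by
$a_j'$. Once the indicators are dropped, exchanging $x_j$ and $x_j'$ shows
that the second and third have the same expectation. Integrating over
$x_j'$, we bound it by
$$\E \left[ \delta_j^4 \, \frac{(\E_{>j} [h Q_j(X)])^2}{a_j} \right]
  \le D^2 \, \E \left[ v_j \frac{(\E_{>j} [h Q_j(X)])^2}{a_j} \right].$$
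Now $v_j$ is constant under $\E_{>j}$, and for $j = j(p,q)$ we have
$\sqrt{v_j} \, Q_j(X) = \sqrt{w_{pq}} \, (\beta_p + \beta_q)$, where
$\beta_p = \beta_p(X)$. We arrive at
\begin{equation} \label{ent-split}
\Ent h \le C_K D^2 \theta^2 \left( m \, \E h
    + \sum_{p, q = 1}^n I_{pq} \right),
\end{equation}
where
$$I_{pq} = \E \left[
    \frac{\bigl( \E_{>j} [ h \beta_p \sqrt{w_{pq}} ] \bigr)^2}{a_j} \right],
    \qquad j = j(p,q).$$

To estimate $I_{pq}$, let $T = \{ q' : j(p,q') > j \}$ and
$W_{pq} = \sum_{q' \in T} w_{pq'}$. By the Cauchy--Schwarz inequality,
$$\bigl( \E_{>j} [ h \beta_p \sqrt{w_{pq}} ] \bigr)^2
  \le \E_{>j} \left[ h \beta_p^2 \frac{w_{pq}}{(1 + W_{pq})^2} \right]
      \E_{>j} \bigl[ h (1 + W_{pq})^2 \bigr].$$
By (b), changing the $p$th row and column changes $h$ by a factor of at most
$e^{|\theta|} \le e^{1/D^2}$. We may therefore apply Lemma \ref{row}, and
then integrate over the remaining entries numbered after $j$, to bound the
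last factor by $C a_j$. Thus
$$I_{pq} \le C \, \E \left[ h \beta_p^2
    \frac{w_{pq}}{(1 + W_{pq})^2} \right].$$
For fixed $p$ and $X$, the intervals $[W_{pq}, W_{pq} + w_{pq})$,
$1 \le q \le n$, are disjoint and have length at most $1$. Hence
$$\sum_{q=1}^n \frac{w_{pq}}{(1 + W_{pq})^2}
    \le 4 \int_0^\infty \frac{du}{(1+u)^2} = 4.$$
By (a) we get $\sum_{p,q} I_{pq} \le C K m \, \E h$, and \eqref{ent-split}
yields \eqref{ent-goal}.

We finish with Herbst's argument. If
$\Lambda(\theta) = \log \E e^{\theta (F(X) - \E F(X))}$, then
\eqref{ent-goal} says that $(\Lambda(\theta) / \theta)' \le C_K m D^2$ for
$0 < |\theta| \le D^{-2}$. Since $\Lambda(\theta) / \theta \to 0$ as
$\theta \to 0$, integration gives
$\Lambda(\theta) \le C_K m D^2 \theta^2$.
\end{proof}


\section{Eigenvalues and singular values of random matrices} \label{rm}

Let
$$\chi(x) = \max \{ 1 - x^2, 0 \}, \qquad
  \varphi(x) = \frac{15}{16} \int_{-\infty}^x \chi(u)^2 \, du.$$
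Then $\varphi$ is a $C^2$ function with $0 \le \varphi' \le 1$, equal to $0$
on $(-\infty, -1]$ and to $1$ on $[1, \infty)$. Our smoothed count of the
eigenvalues of $A \in \Hn$ above the level $s$ is
$$N_s(A) = \Tr \varphi(A - s).$$

Taylor's theorem would express the second order part of $N_s(B) - N_s(A)$ in
terms of matrices on the segment from $A$ to $B$. These are in general not
possible values of $X$, and condition (c) of Proposition \ref{laplace} asks
for a bound in terms of the two endpoints alone. We obtain one by reading
$N_s(B) - N_s(A)$ off the determinant of a unitary matrix, in the spirit of
the Birman--Krein formula for the spectral shift \cite{BK}.

\begin{lemma} \label{trace}
Suppose $A, B \in \Hn$ agree outside the positions $(p,q)$ and $(q,p)$, and
$\delta = |A_{pq} - B_{pq}| \le 1/8$. Then for $0 \le s \le 1$ we have
$|N_s(B) - N_s(A)| \le 1/4$ and
$$|N_s(B) - N_s(A)| \le 2 \delta \, |\varphi'(A - s)_{pq}|
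    + C \delta^2 \bigl( Q^s(A) + Q^s(B) \bigr),$$
where
$$Q^s(A) = r_p(A) \, r_q(A)
    \bigl( |\chi(A - s) e_p| + |\chi(A - s) e_q| \bigr).$$
\end{lemma}

\begin{proof}
Let $\omega(x) = e^{2 \pi i \varphi(x)}$. Each of $|\omega - 1|$,
$|\omega'|$, and $|\omega''|$ is bounded pointwise by $C \chi$. We first
check that for all $x, y \in \R$,
\begin{equation} \label{scalar}
\bigl| \omega(y) - \omega(x) - \omega'(x) (y - x) \bigr|
    \le C (y - x)^2 \, \frac{\chi(x) + \chi(y)}{|x + s - i| \, |y + s - i|}.
\end{equation}
The left side vanishes unless $x$ or $y$ lies in $(-1, 1)$, so we may assume
that the denominator is at most $C (1 + |y - x|)$. If $|y - x| \ge 1/2$, the
left side is at most $C (\chi(x) + \chi(y)) |y - x|$, which suffices. If
$|y - x| < 1/2$, then $\chi \le \frac{4}{3} (\chi(x) + \chi(y))$ between $x$
and $y$, because either $\chi$ is monotone there or $|x| < 1/2$. In this
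case \eqref{scalar} follows from Taylor's theorem.

Now put
$$\Delta = B - A, \qquad d = N_s(B) - N_s(A), \qquad
  L = \Tr \bigl[ \varphi'(A - s) \Delta \bigr].$$
Clearly $|L| \le 2 \delta |\varphi'(A - s)_{pq}| \le 1/4$. Since
$d = \int_0^1 \Tr [\varphi'(A + u \Delta - s) \Delta] \, du$, we also have
$|d| \le 1/4$. It remains to bound $|d - L|$.

Let $(u_j)$ and $(z_l)$ be orthonormal eigenbases of $A - s$ and $B - s$,
with eigenvalues $(\mu_j)$ and $(\nu_l)$, and let
$P_{jl} = |\langle u_j, z_l \rangle|^2$. The matrix
$U = \omega(B - s) \, \omega(A - s)^*$ is unitary, and
$$\Tr (U - I) = \sum_{j,l} P_{jl}
    \bigl( \omega(\nu_l) \overline{\omega(\mu_j)} - 1 \bigr), \qquad
  L = \sum_{j,l} P_{jl} \, \varphi'(\mu_j) (\nu_l - \mu_j).$$
Moreover $\omega' \overline{\omega} = 2 \pi i \varphi'$ and
$P_{jl} (\nu_l - \mu_j)^2 = |\langle \Delta u_j, z_l \rangle|^2$. Hence
\eqref{scalar} gives
\begin{equation} \label{trace-U}
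\bigl| \Tr (U - I) - 2 \pi i L \bigr| \le C R,
\end{equation}
where
$$R = \sum_{j,l} |\langle \Delta u_j, z_l \rangle|^2 \,
  \frac{\chi(\mu_j) + \chi(\nu_l)}{|\mu_j + s - i| \, |\nu_l + s - i|}.$$

Let $e^{i \tau_1}, \ldots, e^{i \tau_n}$ be the eigenvalues of $U$, with
$|\tau_j| \le \pi$. Taking real and imaginary parts in \eqref{trace-U}, we
find
$$\sum_j (1 - \cos \tau_j) \le C R, \qquad
  \Bigl| \sum_j \sin \tau_j - 2 \pi L \Bigr| \le C R.$$
Since $|\tau - \sin \tau| \le C (1 - \cos \tau)$ for $|\tau| \le \pi$, it
follows that $|\sum_j \tau_j - 2 \pi L| \le C R$. On the other hand
$\det U = e^{2 \pi i d}$, so $\sum_j \tau_j \equiv 2 \pi d \pmod{2 \pi}$.
Thus $d - L$ is within $C R$ of an integer. As $|d - L| \le 1/2$, we
conclude that $|d - L| \le C R$.

To estimate $R$, note that
$$|\langle \Delta u_j, z_l \rangle|^2 \le 2 \delta^2
  \bigl( |u_j(p)|^2 |z_l(q)|^2 + |u_j(q)|^2 |z_l(p)|^2 \bigr).$$
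Since $r_p(A)^2 = \sum_j |u_j(p)|^2 / |\mu_j + s - i|^2$, the
Cauchy--Schwarz inequality gives
$$\sum_j \frac{|u_j(p)|^2}{|\mu_j + s - i|} \le r_p(A), \qquad
  \sum_j \frac{\chi(\mu_j) |u_j(p)|^2}{|\mu_j + s - i|}
    \le r_p(A) \, |\chi(A - s) e_p|,$$
and likewise with $q$ in place of $p$ or $B$ in place of $A$. Therefore
\begin{equation*} \begin{split}
R \le {} & 2 \delta^2 \, r_p(A) \, r_q(B)
    \bigl( |\chi(A - s) e_p| + |\chi(B - s) e_q| \bigr) \\
& + 2 \delta^2 \, r_q(A) \, r_p(B)
    \bigl( |\chi(A - s) e_q| + |\chi(B - s) e_p| \bigr).
\end{split} \end{equation*}
Finally, the identity
$(B - i)^{-1} = (I - (B - i)^{-1} \Delta) (A - i)^{-1}$ and
$\|\Delta\| = \delta$ show that $r_j(B) \le 2 r_j(A)$ for every $j$. By
symmetry $r_j(A) \le 2 r_j(B)$, and so
$R \le 4 \delta^2 (Q^s(A) + Q^s(B))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{block}]
Replacing $X$ by $\frac{3}{t} (X - a) - 1$ replaces $D$ by
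$3D/t \le 1/8$. It therefore suffices to show that if $D \le 1/8$, then
\begin{equation} \label{normalized}
\P \bigl[ \lambda_k(X) \le -1 \bigr] \,
\P \bigl[ \lambda_{k+m-1}(X) \ge 2 \bigr] \le e^{-c m / D^2}.
\end{equation}
Let $\psi(y) = \min \{ \max \{ y - k + 1, 0 \}, m \}$, and define
$$F(A) = \int_0^1 \psi \bigl( N_s(A) \bigr) \, ds.$$
If $\lambda_k(A) \le -1$, then $N_s(A) \le k - 1$ for all $s \in [0,1]$, so
$F(A) = 0$. If $\lambda_{k+m-1}(A) \ge 2$, then $N_s(A) \ge k + m - 1$ for
all $s \in [0,1]$, so $F(A) = m$.

We verify the hypotheses of Proposition \ref{laplace} for $F$, with a
universal constant $K$. Let
$$J(A) = \bigl\{ s \in [0,1] : k - 2 \le N_s(A) \le k + m \bigr\},$$
$$\gamma_{pq}(A) = 2 \int_{J(A)} |\varphi'(A - s)_{pq}| \, ds, \qquad
  \beta_p(A) = \int_{J(A)} |\chi(A - s) e_p| \, ds,$$
and note that $0 \le \beta_p \le 1$. The function $s \mapsto N_s(A)$ is
nonincreasing, with derivative $-\Tr \varphi'(A - s)$. Thus $J(A)$ is an
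interval, possibly empty, and
$$\int_{J(A)} \Tr \varphi'(A - s) \, ds \le m + 2 \le 3m.$$
Since $J(A)$ has length at most $1$, $(\varphi')^2 \le \varphi'$, and
$\chi^2 = \frac{16}{15} \varphi'$, the Cauchy--Schwarz inequality gives
$$\sum_{p \le q} \gamma_{pq}(A)^2
    \le 4 \int_{J(A)} \Tr \bigl[ \varphi'(A - s)^2 \bigr] \, ds \le 12 m,$$
$$\sum_p \beta_p(A)^2
    \le \int_{J(A)} \Tr \bigl[ \chi(A - s)^2 \bigr] \, ds \le 4m.$$
This proves (a).

Suppose $A$ and $B$ agree outside the $p$th row and column, and let $A'$ be
the common submatrix which remains when these are deleted. By Cauchy's
interlacing theorem (see \cite{Bhatia}), both $N_s(A)$ and $N_s(B)$ lie
between $N_s(A')$ and $N_s(A') + 1$. Since $\psi$ is 1-Lipschitz, (b)
follows.

Now let $A$ and $B$ be as in (c). By Lemma \ref{trace},
$|N_s(A) - N_s(B)| \le 1/4$. Since $\psi$ is constant on each side of
$[k - 1, k + m - 1]$, we have $\psi(N_s(A)) = \psi(N_s(B))$ unless $s$ lies
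in both $J(A)$ and $J(B)$. Hence
$$|F(A) - F(B)| \le \int_{J(A) \cap J(B)} |N_s(A) - N_s(B)| \, ds.$$
We bound the integrand by the second estimate of Lemma \ref{trace}.
Integrating the terms which involve $A$ over all of $J(A)$, and the term
which involves $B$ over all of $J(B)$, we obtain (c).

Proposition \ref{laplace} now applies, with a universal constant
$C_0 = C_K$ which we may take to be at least $1$. By Markov's inequality,
for $0 < \theta \le D^{-2}$,
\begin{equation*} \begin{split}
\P [F(X) = 0] \, \P [F(X) = m]
& \le e^{-\theta m} \, \E e^{-\theta F(X)} \, \E e^{\theta F(X)} \\
& \le \exp \bigl[ -\theta m + 2 C_0 m D^2 \theta^2 \bigr].
\end{split} \end{equation*}
The choice $\theta = 1 / (4 C_0 D^2)$ gives \eqref{normalized}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{single}]
For $t \ge 24 D$, apply Theorem \ref{block} with $m = 1$, first with
$a = \M \lambda_k(X)$ and then with $a = \M \lambda_k(X) - t$. This bounds
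each tail by $2 e^{-c t^2 / D^2}$. For $t < 24 D$, the right side of
\eqref{single-ineq} is at least $1$, provided we take
$c \le (\log 4) / 24^2$.
\end{proof}

Integrating \eqref{single-ineq} shows that the mean and median of
$\lambda_k(X)$ differ by at most $CD$. Together with a union bound, this
gives
$$\E \max_{1 \le k \le n} |\lambda_k(X) - \E \lambda_k(X)|
    \le C D \sqrt{\log (2n)}.$$

The bound \eqref{block-ineq} has the same form as the one known for Gaussian
matrices. If $\lambda_k(A) \le a$ and $\lambda_{k+m-1}(B) \ge a + t$, then
by the Hoffman--Wielandt inequality the Hilbert--Schmidt distance from $A$
to $B$ is at least $t \sqrt{m}$. For independent real Gaussian entries with
variances at most $D^2$, Gaussian concentration (see \cite{Ledoux})
therefore gives \eqref{block-ineq} for all $t > 0$.

For bounded entries, some restriction on $t$ is needed. Let $X$ be diagonal,
with entries equal to $0$ or $D$ with probability $1/2$ each, and take
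$k = \lfloor n/2 \rfloor$, $m = \lfloor \sqrt{n} \rfloor$, $a = 0$, and
$t = D$. By the central limit theorem, both probabilities in
\eqref{block-ineq} stay bounded away from $0$ as $n \to \infty$.

\medskip

We turn to the sharpness of the exponents. Let $Y$ be a $d \times d$
symmetric matrix with independent entries equal to $\pm D/2$ with
probability $1/2$ each, let $u = d^{-1/2} (1, \ldots, 1)$, and let
$X = 2 b I_{k-1} \oplus (b \, u u^* + Y)$. As $b \to \infty$,
$\lambda_k(X) - b$ converges to $\langle Y u, u \rangle$. As
$d \to \infty$, this in turn converges in distribution to a centered normal
variable with variance $D^2 / 2$. So for every $k$, Theorem \ref{single} is
optimal up to the values of the constants.

For Theorem \ref{block}, let $t = dD$ with $d$ a positive integer. Let $X$
be the direct sum of $t I_{k-1}$ and $m$ independent $d \times d$ symmetric
matrices whose independent entries equal $0$ or $D$ with probability $1/2$
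each. If all the random entries equal $0$, then $\lambda_k(X) = 0$. If they
all equal $D$, then $\lambda_{k+m-1}(X) = t$. With $a = 0$, the left side of
\eqref{block-ineq} is therefore at least
$$2^{-m d (d+1)} \ge 4^{-m t^2 / D^2}.$$

Our proof uses the fact that each independent variable occupies a single
pair of entries. Some structure of this kind is necessary, as one sees by
recasting in matrix form Talagrand's example \cite{Tal3} of a poorly
concentrated Lipschitz function on the cube. Let $N$ be even, let $\xi$ be
uniform on $\{0,1\}^N$, let
$\mathcal{A} = \{ z \in \{0,1\}^N : \sum_j z_j \le N/2 \}$, and set
$$Y(\xi) = \bigoplus_{z \in \mathcal{A}}
  \begin{pmatrix} 0 & (\xi - z)^* \\ \xi - z & 0 \end{pmatrix}.$$
Then $Y$ is affine in $\xi$ and $\| Y(\xi) - Y(\xi') \| = |\xi - \xi'|$. So
every eigenvalue is a 1-Lipschitz function of $\xi$, and Theorem
\ref{Talagrand} applies to $\lambda_1(Y)$. But for $k = |\mathcal{A}|$,
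$$\lambda_k(Y) = \min_{z \in \mathcal{A}} |\xi - z|
  = \Bigl( \max \Bigl\{ \sum_j \xi_j - \frac{N}{2}, \, 0 \Bigr\}
    \Bigr)^{1/2}.$$
This has median $0$, and exceeds $N^{1/4}$ with probability bounded away
from $0$ as $N \to \infty$.

\medskip

We close with the singular values $s_1 \ge s_2 \ge \cdots$ of a rectangular
matrix. The following result removes the factor $k$ from the exponent in
\cite[Theorem 9]{Meckes}, and covers in particular the smallest singular
value.

\begin{thm} \label{singular}
Let $Y$ be an $n_1 \times n_2$ random matrix with independent complex
entries, each supported in a set of diameter at most $D$. Then for
$1 \le k \le \min \{n_1, n_2\}$ and $t > 0$,
$$\P \bigl[ |s_k(Y) - \M s_k(Y)| \ge t \bigr] \le 4 e^{-c t^2 / D^2}.$$
Moreover, if $k \le k + m - 1 \le \min \{n_1, n_2\}$, $a \in \R$, and
$t \ge 24 D$, then
$$\P \bigl[ s_k(Y) \le a \bigr] \, \P \bigl[ s_{k+m-1}(Y) \ge a + t \bigr]
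    \le e^{-c m t^2 / D^2}.$$
\end{thm}

\begin{proof}
The matrix
$X = \left( \begin{smallmatrix} 0 & Y \\ Y^* & 0 \end{smallmatrix} \right)$
satisfies the hypotheses of Theorems \ref{single} and \ref{block}, and
$\lambda_k(X) = s_k(Y)$ for $k \le \min \{n_1, n_2\}$.
\end{proof}


\end{document}
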